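\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem*{ques}{Question}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Qbb}{{\mathbb{Q}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\Tbb}{{\mathbb{T}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cE}{{\mathscr E}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qede}{\hfill$\lrcorner$}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\title[Characteristic varieties in arbitrary characteristic]{Characteristic
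varieties of hyperplane arrangements in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the characteristic varieties of a complex hyperplane arrangement
are finite unions of torsion translates of subtori, in every cohomological
degree and for coefficient fields of every characteristic. The components belong
to a finite list read from the intersection lattice: each is cut out by
requiring trivial monodromy around a family of edges that covers the arrangement
uniformly, as the base locus of a multinet does.

The proof uses neither Hodge theory nor Galois actions. It applies to every
nonsingular variety with a nonsingular projective compactification of vanishing
first Betti number, and it allows a twist by a local system of any rank.

We deduce that the mod~$p$ Betti numbers of congruence covers of level prime
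to~$p$ are polynomially periodic. We also show that the exponent of the torsion
in the homology of a finite abelian cover divides a fixed integer times a fixed
power of the degree.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{}\label{setting}
This note concerns the dependence of the twisted cohomology of an arrangement
complement on the local system of coefficients.

Let $\cA$ be an arrangement of $d\ge 1$ hyperplanes in $\Pbb^n_\Cbb$, with
complement~$M$, and let $K$ be an algebraically closed field. The rank~$1$ local
systems $K_t$ on $M$ are parametrized by their monodromies around the
hyperplanes, that is, by the torus
\[
\Tbb=\Big\{t\in (K^*)^{\cA} : \prod_{H\in\cA} t_H=1\Big\}.
\]
Write $b^q(t)=\dim_K H^q(M,K_t)$. The {\em characteristic varieties\/} of $\cA$
over $K$ are the closed sets $V^q_k(K)=\{t\in\Tbb : b^q(t)\ge k\}$.

For $K=\Cbb$ these sets are finite unions of torsion translates of subtori. This
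follows from theorems of Arapura (\cite{Ar}) and Budur--Wang (\cite{BW}), which
extend work of Green--Lazarsfeld and Simpson to quasi-projective varieties. The
proofs need coefficients of characteristic~$0$. On the other hand, it is the
varieties in characteristic~$p$ that detect torsion in the homology of covers
and Milnor fibers (\cite{CDS}, \cite{DS}), and there is some reason for caution:
Falk has shown that their infinitesimal counterparts, the resonance varieties,
may have nonlinear components in characteristic~$p$ (\cite{Fa}).

\begin{ques}
Does the structure theorem for characteristic varieties hold over every field?
If so, which translated tori can occur?
\end{ques}

In degree $q=1$, methods from geometric group theory are available over any
field; see Delzant's theorem on K\"ahler groups (\cite{De}). In higher degree
the question has been open, to our knowledge, even for arrangements. We answer
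its first part affirmatively, and we confine the components to an explicit
combinatorial list.

\subsection{}
An {\em edge\/} of $\cA$ is a nonempty intersection $F$ of one or more of its
hyperplanes. It is {\em dense\/} if the matroid of the hyperplanes containing
$F$ is connected; in particular, hyperplanes are dense edges. We say that a set
$B$ of dense edges is {\em balanced\/} if there are positive integers $n_F$,
$F\in B$, such that
\[
\sum_{F\in B,\ F\subseteq H} n_F \quad\text{is the same for all $H\in\cA$.}
\]
The empty set is balanced. A {\em balanced layer\/} is a connected component of
a group
\[
\Tbb_B=\Big\{t\in\Tbb : \prod_{H\supseteq F} t_H=1 \text{ for all } F\in B\Big\},
\qquad \text{$B$ balanced.}
\]
There are finitely many balanced layers, and they are determined by the
intersection lattice. Each $t\in \Tbb$ lies in a smallest one, denoted $Y(t)$.

\begin{theorem}\label{mainintro}
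Over every algebraically closed field $K$, and for every $q$, the number
$b^q(t)$ depends only on $Y(t)$. It equals the generic value of $b^q$ on $Y(t)$.
\end{theorem}

\begin{corol}\label{strintro}
Every irreducible component of $V^q_k(K)$ is a balanced layer. In particular, it
is the translate of a subtorus by a character of order at most $d^{d/2}$.
\end{corol}

For $K=\Cbb$, part of this information can be extracted from earlier work. The
polytopes of Libgober (\cite{Li}) and Budur (\cite{Bu}) describe the jumps of
$b^q$ on unitary characters in terms of monodromies around edges. In degree~$1$,
the components through the identity are governed by the multinets of Falk and
Yuzvinsky (\cite{FY}), whose base loci are balanced. The case $Y(t)=\Tbb$ is a
nonresonance criterion in the spirit of Cohen--Dimca--Orlik (\cite{CDO}) and of
a recent refinement by B.~Xie, and we claim no novelty for that case.
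Theorem~\ref{mainintro} adds the restriction to balanced sets for all components
in all degrees, translated or not, and it removes the hypothesis on the
characteristic.

\subsection{}
The linearity of the divisor is only used to make the list explicit. Say that a
variety $U$ has a {\em regular compactification\/} if it is the complement of a
divisor with simple normal crossings in a connected nonsingular complex
projective variety $X$ with $b_1(X)=0$. All complements of projective
hypersurfaces are of this type.

\begin{theorem}\label{genintro}
Assume that $U$ has a regular compactification, and let $\cN$ be any local
system of finite-dimensional $K$-vector spaces on $U$. Then
\[
\{t\in \Hom(H_1(U,\Zbb),K^*) : \dim_K H^q(U,\cN\otimes K_t)\ge k\}
\]
is a finite union of translates of subtori. For $\cN=K$, they are torsion
translates.
\end{theorem}

No semisimplicity or geometric origin is required of $\cN$.

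\subsection{}
For a finite quotient $G$ of $H_1(U,\Zbb)$, let $U_G$ be the corresponding cover
of $U$. Write $U_N$ for the congruence cover, with
$G=H_1(U,\Zbb)\otimes \Zbb/N\Zbb$.

\begin{theorem}\label{covintro}
Assume that $U$ has a regular compactification. There are positive integers
$\delta$ and $e$ with the following properties.
\begin{itemize}
\item For $N$ invertible in $K$, the dimension of $H^q(U_N,K)$ is a polynomial
in $N$ whose coefficients depend on $N$ only through $\gcd(N,\delta)$.
\item For every $G$, the torsion subgroup of $H_q(U_G,\Zbb)$ is annihilated by
$e\,|G|^{q+3}$.
\end{itemize}
For an arrangement complement, $\delta$ is determined by the intersection
lattice.
\end{theorem}

The first statement extends to characteristic $p$ the polynomial periodicity
proved by Sarnak and Adams in characteristic~$0$ (\cite{SA}). By the second, only
finitely many primes can occur as orders of torsion classes in abelian covers
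without dividing the degree.

\subsection{}
All these results follow from Theorem~\ref{relthm}: relative to the region where
a suitable monomial $f$ is small, cohomology is unchanged by twisting along a
whole torus of characters. The Morse theory of such `master functions' is a
classical tool for generic weights, see for example \cite{OT} and \cite{Si}.
Tilting the flow so as to separate the thimbles is a standard device of
Picard--Lefschetz theory (cf.~\cite{Ph}), also used by Kontsevich and Soibelman
for closed $1$-forms. We apply it to arbitrarily degenerate critical loci, about
which we only need to know that they are projective.

We do not treat compactifications with $b_1>0$. We also make no claim that the
value of $b^q$ on a balanced layer is combinatorial, except in the case of
Corollary~\ref{comb}.

\section{Master functions}\label{master}

\subsection{}\label{notation}
Let $X$ be a connected nonsingular complex projective variety. Let
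$D=\bigcup_{i\in I} D_i$ be a divisor with simple normal crossings, with
irreducible components $D_i$, and let $U=X\smallsetminus D$. No hypothesis on
$b_1(X)$ is needed in this section.

Consider a morphism
\[
g=(g_1,\dots,g_m): U \to (\Cbb^*)^m .
\]
A monomial $f=g_1^{k_1}\cdots g_m^{k_m}$, $k_a\in \Zbb$, is {\em admissible\/} if
$\ord_{D_i} f\ne 0$ whenever $\ord_{D_i} g_a\ne 0$ for some $a$. For $\eps>0$ we
let
\[
U_{<\eps}=\{x\in U : |f(x)|<\eps\}.
\]

\begin{theorem}\label{relthm}
Let $f$ be admissible. Then the following holds for all sufficiently
small~$\eps$. For every commutative ring $R$, every local system $\cF$ of
$R$-modules on $U$, and every local system $\cE$ of free $R$-modules of rank~$1$
on $(\Cbb^*)^m$,
\[
H^q(U,U_{<\eps};\cF\otimes g^*\cE)\cong H^q(U,U_{<\eps};\cF)
\]
for all $q$.
\end{theorem}

This is a consequence of a statement that does not involve coefficients. The set
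$Z$ appearing in it plays the role of the union of the Lefschetz thimbles
of~$f$.

\begin{lemma}\label{flow}
Let $f$ be admissible. There are a closed subset $Z\subseteq U$, an open
neighborhood $V$ of $Z$ in $U$, and a number $\eps_0>0$ such that
\begin{itemize}
\item[(a)] for $0<\eps\le \eps_0$, the set $U_{<\eps}$ is contained in
$U\smallsetminus Z$, and the inclusion is a homotopy equivalence;
\item[(b)] $g|_V$ lifts continuously along $\exp:\Cbb^m\to(\Cbb^*)^m$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{relthm}]
Let $\eps\le \eps_0$. By (a) and excision,
\[
H^q(U,U_{<\eps};\cF)\cong H^q(U,U\smallsetminus Z;\cF)
\cong H^q(V,V\smallsetminus Z;\cF),
\]
and the same holds for $\cF\otimes g^*\cE$. By (b), the local system $g^*\cE$ is
trivial on $V$.
\end{proof}

\subsection{}
We construct $Z$ by means of a flow on $X$.

\begin{proof}[Proof of Lemma~\ref{flow}]
{\em The critical locus.\/} Let $X^\circ\subseteq X$ be the complement of those
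$D_i$ along which $f$ has nonzero order. Since $f$ is admissible, the functions
$g_a$ have neither zeros nor poles on $X^\circ$, so $g$ extends to a morphism
$X^\circ\to (\Cbb^*)^m$.

View $\omega=df/f$ as a section of the vector bundle $\Omega^1_X(\log D)$, and
let $C\subseteq X$ be its zero locus. The residue of $\omega$ along $D_i$ is the
constant $\ord_{D_i} f$, hence $C\subseteq X^\circ$. Since $C$ is projective and
$(\Cbb^*)^m$ is affine,
\begin{equation*}
\tag{*}
\text{the set $g(C)$ is finite.}
\end{equation*}
In particular $\Sigma=f(C)$ is a finite subset of $\Cbb^*$. Choose $\eps_0>0$
smaller than $|c|$ for all $c\in \Sigma$.

Next, choose $\eta=-1+\sqrt{-1}\,\theta$, with $\theta\in\Rbb$, so that the
spirals $\{c\,e^{-\eta s}: s\in \Rbb\}$, $c\in\Sigma$, are pairwise disjoint.
This excludes only countably many $\theta$. Indeed, if $c'=c\,e^{-\eta s}$ with
$c'\ne c$, then $s=\log|c'/c|$ is nonzero, and $\theta s$ is determined modulo
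$2\pi$. With this choice, the map
\begin{equation*}
\tag{$\dagger$}
\Sigma\times [0,\infty)\to \Cbb^*,\qquad (c,s)\mapsto c\,e^{-\eta s}
\end{equation*}
is continuous, injective, and proper, so it is a closed embedding.
\smallskip

{\em The flow.\/} Using a Hermitian metric, choose a $C^\infty$ section $v$ of
$T_X(-\log D)$ over $X\smallsetminus C$ with $\omega(v)=\eta$. It determines a
real vector field on $X\smallsetminus C$, tangent to every $D_i$. Its local flow
$\varphi_s$ therefore preserves $U\smallsetminus C$, and on this set
\[
f(\varphi_s(x))=e^{\eta s}f(x).
\]
For $x\in X\smallsetminus C$, let $\tau(x)\in(0,\infty]$ be the lifetime of the
forward trajectory of $x$. Set $\tau=0$ and $\varphi_0=\mathrm{id}$ on $C$.
Since $X$ is compact, $\tau$ is bounded below by a positive constant outside any
given open neighborhood of $C$. We define
\[
Z=\{x\in U: \tau(x)<\infty\}.
\]

Let $x\in Z\smallsetminus C$. As $s$ increases to $\tau(x)$, the lifetime
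$\tau(\varphi_s(x))=\tau(x)-s$ tends to~$0$, so $\varphi_s(x)$ eventually stays
in any given neighborhood of $C$. Therefore the limit $e^{\eta\tau(x)}f(x)$ of
$f(\varphi_s(x))$ belongs to $\Sigma$. That is,
\begin{equation*}
\tag{$\ddagger$}
f(x)=c\,e^{-\eta \tau(x)}\quad\text{for some $c\in\Sigma$.}
\end{equation*}
This also holds for $x\in Z\cap C$. Since $(\dagger)$ is an embedding, it
follows that $\tau$ is continuous on $Z$.
\smallskip

{\em Proof of (a).\/} Let $\eps\le\eps_0$. By $(\ddagger)$, the sets $Z$ and
$U_{<\eps}$ are disjoint. Hence a point $x\in U$ lies outside $Z$ if and only if
$x\notin C$ and $\varphi_s(x)$ is defined and belongs to $U_{<\eps}$ for some
$s\ge 0$. This is an open condition, so $Z$ is closed in $U$.

For $x\in U\smallsetminus Z$ and $0\le u\le 1$, let
\[
h_u(x)=\varphi_{u\sigma(x)}(x),\qquad
\sigma(x)=\max\big(0,\log (2|f(x)|/\eps)\big).
\]
This homotopy starts at the identity and preserves both $U\smallsetminus Z$ and
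$U_{<\eps}$, and $h_1$ maps $U\smallsetminus Z$ into $U_{<\eps}$. Thus $h_1$ is a
homotopy inverse of the inclusion.
\smallskip

{\em Proof of (b).\/} By (*), we may choose small disjoint open balls in
$(\Cbb^*)^m$ around the points of $g(C)$. The inverse image $W\subseteq X^\circ$
of their union is an open neighborhood of $C$, and $g|_W$ lifts to $\Cbb^m$.
Choose $\tau_0>0$ such that $\tau>\tau_0$ on $X\smallsetminus W$, and define
\[
h'_u: Z\to U,\qquad h'_u(x)=\varphi_{u\max(0,\,\tau(x)-\tau_0)}(x),
\qquad 0\le u\le 1.
\]
This homotopy is continuous: it is stationary on the open subset
$\{\tau<\tau_0\}$ of $Z$, and it is a composition of continuous maps on the open
subset $Z\smallsetminus C$. The map $h'_0$ is the inclusion. On $h'_1(Z)$ we have
$\tau\le\tau_0$, so $h'_1(Z)\subseteq W$ and $g\circ h'_1$ lifts to $\Cbb^m$. By
the homotopy lifting property, $g|_Z$ has a continuous lift
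$\ell=(\ell_1,\dots,\ell_m)$.

By Tietze's theorem, $\ell$ extends to a continuous map $U\to\Cbb^m$. The set
\[
V=\{x\in U: |g_a(x)e^{-\ell_a(x)}-1|<1 \text{ for } a=1,\dots,m\}
\]
is open and contains $Z$. On $V$, the functions $\ell_a+\log(g_a e^{-\ell_a})$,
formed with the principal branch of the logarithm, give the required lift.
\end{proof}

\subsection{}
To pass from relative to absolute cohomology we need to control $U_{<\eps}$.
Only the divisors along which $f$ {\em vanishes\/} matter for this purpose, and
this asymmetry is the source of the balancing condition. Let
$I_+=\{i\in I:\ord_{D_i} f>0\}$. For a local system $\cF$ of $R$-modules on $U$,
denote by $T_i$ its monodromy along a meridian of $D_i$; this is well defined up
to conjugation.

\begin{lemma}\label{small}
Let $f$ be admissible, and let $\eps\le\eps_0$.
\begin{itemize}
\item[(a)] If $T_i-1$ is invertible for all $i\in I_+$, then
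$H^q(U_{<\eps},\cF)=0$ for all $q$.
\item[(b)] If $\cF$ is free of rank~$1$ and $T_i-1$ divides $r\in R$ for all
$i\in I_+$, then $r^{q+1}$ annihilates $H^q(U_{<\eps},\cF)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the Leray spectral sequences of the inclusions
$j_\eps:U_{<\eps}\hookrightarrow X$, and take their direct limit as $\eps\to 0$.
By Lemma~\ref{flow}(a), the restriction maps between the groups
$H^q(U_{<\eps},\cF)$ are isomorphisms. Sheaf cohomology on the compact space $X$
commutes with direct limits, so we obtain a spectral sequence
\[
H^a(X,\cH^b)\Longrightarrow H^{a+b}(U_{<\eps},\cF),\qquad
\cH^b=\varinjlim_\eps R^b j_{\eps*}\cF .
\]
At most $q+1$ terms contribute in degree $q$. Thus it suffices to show that the
stalks of the sheaves $\cH^b$ vanish in case (a), and are annihilated by $r$ in
case (b). The stalk at $x$ is the direct limit of the groups
$H^b(P\cap U_{<\eps},\cF)$, over $\eps$ and over neighborhoods $P$ of~$x$.

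If $x$ lies on no $D_i$ with $i\in I_+$, then $1/f$ is holomorphic near $x$.
Hence $P\cap U_{<\eps}$ is empty for small $P$ and $\eps$, and the stalk is $0$.

Assume then that $x\in D_i$ with $i\in I_+$. Choose coordinates centered at $x$
in which $D$ is given by $z_1\cdots z_k=0$ and $D_i$ by $z_1=0$. The function $f$
is a unit times $z_1^{a_1}\cdots z_k^{a_k}$, with $a_1>0$; absorbing a root of
the unit into $z_1$, we may assume that $f=z_1^{a_1}\cdots z_k^{a_k}$. If $P$ is a
polydisk of radius $\rho$, then $P\cap U_{<\eps}$ is the product of $(S^1)^k$, of
a polydisk in the remaining coordinates, and of the nonempty convex set
\[
\Big\{y\in\Rbb^k : y_j<\log\rho \text{ for all $j$},\ \sum_j a_jy_j<\log\eps\Big\}.
\]
Its cohomology is therefore the group cohomology $H^b(\Zbb^k,F)$, where $F$ is a
stalk of~$\cF$. Since $\Zbb^k$ is abelian, $T_i$ is an automorphism of the module
$F$, and it induces the identity in cohomology. So $T_i-1$ induces zero. In case
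(a) it also induces an isomorphism, hence $H^b(\Zbb^k,F)=0$. In case (b) it is
multiplication by a divisor of~$r$, hence $r$ annihilates $H^b(\Zbb^k,F)$.
\end{proof}

\section{Characteristic varieties}\label{charvar}

\subsection{}\label{balanced}
From now on we assume that $b_1(X)=0$. We write $H_1=H_1(U,\Zbb)$, and we denote
by $\gamma_i\in H_1$ the class of a meridian of $D_i$.

Every $\lambda\in H^1(U,\Zbb)=\Hom(H_1,\Zbb)$ is then induced by a morphism
$f:U\to\Cbb^*$, with $\ord_{D_i}f=\lambda(\gamma_i)$. Indeed, in the exact
sequence
\[
H^1(X,\Zbb)\to H^1(U,\Zbb)\to \Zbb^I\to H^2(X,\Zbb)
\]
the first group is $0$, so $\lambda$ is determined by the divisor
$\sum_i\lambda(\gamma_i)D_i$. This divisor has class $0$ in $H^2(X,\Zbb)$, and it
is principal because $H^1(X,\cO_X)=0$.

A subset $B\subseteq I$ is {\em balanced\/} if $\sum_{i\in B} n_i\gamma_i=0$ in
$H_1\otimes\Qbb$ for some positive integers~$n_i$. Unions of balanced sets are
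balanced, so every $S\subseteq I$ has a largest balanced subset, which we denote
by $S^b$. We let $Q_B$ be the quotient of $H_1$ by the subgroup generated by the
$\gamma_i$, $i\in B$.

\begin{lemma}\label{choice}
For every $S\subseteq I$ there are a morphism $g:U\to(\Cbb^*)^m$ and an
admissible monomial $f$ such that
\begin{itemize}
\item[(a)] $g_*:H_1\to \Zbb^m$ is the projection onto $Q_{S^b}$ modulo torsion;
\item[(b)] $\ord_{D_i}f\le 0$ for all $i\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda=\Hom(Q_{S^b},\Zbb)\subseteq H^1(U,\Zbb)$, and let $g_1,\dots,g_m$
induce a basis of $\Lambda$. Then (a) holds.

The images in $Q_{S^b}\otimes\Qbb$ of the $\gamma_i$, $i\in S\smallsetminus S^b$,
satisfy no nontrivial relation with nonnegative coefficients. Otherwise we could
lift such a relation to $H_1\otimes \Qbb$ and add a large multiple of a positive
relation on $S^b$, obtaining a balanced subset of $S$ larger than~$S^b$. By
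Gordan's theorem of the alternative, the open cone
\[
\{\lambda\in\Lambda\otimes\Rbb: \lambda(\gamma_i)<0 \text{ for all }
i\in S\smallsetminus S^b\}
\]
is nonempty. It therefore contains a point $\lambda\in\Lambda$ such that
$\lambda(\gamma_i)\neq 0$ for every $i\in I$ for which $\gamma_i$ is not
annihilated by all of $\Lambda$. The monomial $f$ inducing $\lambda$ is
admissible and satisfies (b).
\end{proof}

\subsection{}
Let $K$ be an algebraically closed field, and let $\Tbb=\Hom(H_1,K^*)$. For
$B\subseteq I$ let $\Tbb_B=\Hom(Q_B,K^*)\subseteq\Tbb$, with its reduced
structure. Its identity component $\Tbb_B^\circ$ is the torus of characters that
are trivial on the torsion of $Q_B$.

Fix a local system $\cN$ of finite-dimensional $K$-vector spaces on $U$. For
$t\in\Tbb$, let $S(t)$ be the set of $i\in I$ such that the monodromy of
$\cN\otimes K_t$ around $D_i$ has $1$ as an eigenvalue, and let
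\[
Y(t)=t\cdot \Tbb^\circ_{S(t)^b}.
\]

\begin{theorem}\label{mainthm}
Let $t\in\Tbb$. For all $s$ in a dense open subset of $Y(t)$, and for all $q$,
\[
H^q(U,\cN\otimes K_s)\cong H^q(U,\cN\otimes K_t).
\]
\end{theorem}

\begin{proof}
Choose $g$ and $f$ as in Lemma~\ref{choice}, for $S=S(t)$. By part (a) of that
lemma, for every $s\in Y(t)$ there is a rank~$1$ local system $\cE$ on
$(\Cbb^*)^m$ such that $K_s\cong K_t\otimes g^*\cE$. Theorem~\ref{relthm} gives
\[
H^q(U,U_{<\eps};\cN\otimes K_s)\cong H^q(U,U_{<\eps};\cN\otimes K_t).
\]
By part (b), $S(t)$ is disjoint from $I_+$. Lemma~\ref{small}(a) then identifies
the right-hand side with $H^q(U,\cN\otimes K_t)$.

If $i\in I_+$, then $g_*\gamma_i\ne 0$, so the function $s\mapsto s(\gamma_i)$ is
not constant on the irreducible variety $Y(t)$. Now $i\in S(s)$ precisely when
$s(\gamma_i)^{-1}$ is one of the finitely many eigenvalues of the monodromy of
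$\cN$ around $D_i$. Thus $S(s)$ is disjoint from $I_+$ for all $s$ in a dense
open subset of $Y(t)$. For these $s$, Lemma~\ref{small}(a) identifies the
left-hand side with $H^q(U,\cN\otimes K_s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genintro}]
Since $U$ has the homotopy type of a finite complex, the groups
$H^q(U,\cN\otimes K_t)$ are computed by matrices whose entries are regular
functions of $t$. Hence the locus in the statement is closed. By
Theorem~\ref{mainthm}, if it contains $t$ then it contains $Y(t)$, so it is a
union of sets of this form.

There are only finitely many such sets. Indeed, $Y(t)$ is a connected component
of
\[
\{s\in\Tbb: s(\gamma_i)=t(\gamma_i) \text{ for all } i\in S(t)^b\},
\]
and for $i\in S(t)$ there are finitely many possible values of $t(\gamma_i)$.

If $\cN=K$, these values equal $1$, so $Y(t)$ is a component of $\Tbb_B$ for
$B=S(t)^b$. Writing $Q_B$ as the sum of its torsion subgroup and a free group, we
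see that each component of $\Tbb_B$ contains a character whose order divides the
exponent of that torsion subgroup.
\end{proof}

In the rest of the paper we take $\cN=K$, so that
$S(t)=\{i: t(\gamma_i)=1\}$. We call {\em balanced layers\/} the components of the
groups $\Tbb_B$ with $B$ balanced. If $t\in \Tbb_B$ and $B$ is balanced, then
$B\subseteq S(t)^b$. Therefore $Y(t)$ is the smallest balanced layer
containing~$t$. We denote by $\delta$ the least common multiple of the exponents
of the torsion subgroups of the groups $Q_B$, for $B$ balanced.

\subsection{}
We now specialize to arrangements.

\begin{proof}[Proof of Theorem~\ref{mainintro} and Corollary~\ref{strintro}]
Blowing up the dense edges of $\cA$ in order of increasing dimension gives a
compactification $X$ of $M$ whose boundary has simple normal crossings, with one
component $D_F$ for each dense edge $F$ (\cite{DP}, \cite{STV}). This variety is
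rational, so $b_1(X)=0$. The group $H_1$ is generated by the meridians
$\gamma_H$, subject to the single relation $\sum_H\gamma_H=0$, and the meridian
of $D_F$ is $\gamma_F=\sum_{H\supseteq F}\gamma_H$. Hence $\sum_F n_F\gamma_F=0$
if and only if $\sum_{F\subseteq H}n_F$ is independent of $H$. The two
definitions of balanced layer therefore agree, and Theorem~\ref{mainintro} is a
particular case of Theorem~\ref{mainthm}.

As in the proof of Theorem~\ref{genintro}, it follows that $V^q_k(K)$ is a finite
union of balanced layers. These are irreducible, so every component of $V^q_k(K)$
is one of them. Finally, $Q_B$ is presented by a matrix with entries $0$ and $1$
on $d$ generators. The order of its torsion subgroup divides a nonzero minor of
this matrix, and is at most $d^{d/2}$ by Hadamard's inequality.
\end{proof}

\begin{example}
Let $\cA$ be the deleted $B_3$ arrangement, consisting of the eight lines
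\[
x,\quad y,\quad x-y,\quad x+y,\quad x-z,\quad x+z,\quad y-z,\quad y+z
\]
in $\Pbb^2$. Give weight $1$ to the four points $(1:\pm1:\pm1)$, and weight $2$ to
the three coordinate points. Every line has total weight $4$, so these seven
dense edges form a balanced set $B$. Solving the corresponding equations gives
\[
\Tbb_B=\{(u^{-2},\,u^2,\,a,\,a,\,u,\,u,\,au^{-1},\,au^{-1}) : u\in K^*,\ a^2=1\}.
\]
For $K=\Cbb$, the layer $a=-1$ is the translated component of $V^1_1(\Cbb)$
discovered by Suciu (\cite{Su}). In characteristic~$2$ it coincides with the
layer $a=1$; this is the phenomenon behind the $2$-torsion found in \cite{CDS}.
\qede
\end{example}

In characteristic $0$, the value of $b^q$ on a layer through the identity can be
computed.

\begin{corol}\label{comb}
Let $K=\Cbb$, and assume that $Y(t)$ contains the identity; this is the case if
$t$ has finite order prime to $\delta$. Then $b^q(t)$ is the dimension of the
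$q$-th cohomology group of the complex $(H^*(M,\Cbb),\lambda\,\cup)$, for
$\lambda$ general in the Lie algebra of $Y(t)$. In particular, $b^q(t)$ is
determined by $t$ and by the intersection lattice.
\end{corol}

\begin{proof}
The group $\Tbb_B/\Tbb_B^\circ$ is annihilated by $\delta$ for every balanced $B$,
which proves the assertion on the order. For $\lambda\in H^1(M,\Cbb)$ close
to~$0$, the complex in the statement computes the cohomology of $M$ with
coefficients in the character $\exp\lambda$ (\cite{ESV}, \cite{STV}). The
exponentials of small general elements of the Lie algebra of $Y(t)$ are Zariski
dense in $Y(t)$, so the formula follows from Theorem~\ref{mainintro}. The ring
$H^*(M,\Cbb)$ is determined by the lattice, by the theorem of Orlik and Solomon
(\cite{OS}).
\end{proof}

\section{Abelian covers}\label{covers}

\subsection{}
We return to the general situation of \S\ref{balanced}. For a balanced layer $Y$,
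let $b^q(Y)$ be the generic value of $b^q(t)=\dim_K H^q(U,K_t)$ on $Y$. If $Y$ is
a coset of $\Tbb^\circ_B$, let $o(Y)$ be its order in $\Tbb/\Tbb_B^\circ$; this
number divides $\delta$. Order the balanced layers by reverse inclusion, let
$\mu$ be the M\"obius function of this finite poset, and set
\[
c^q(Y)=\sum_{Y'\supseteq Y}\mu(Y',Y)\, b^q(Y').
\]
The first part of Theorem~\ref{covintro} has the following explicit form.

\begin{theorem}\label{period}
If $N$ is invertible in $K$, then
\[
\dim_K H^q(U_N,K)=\sum_{Y\,:\ o(Y)\mid N} c^q(Y)\, N^{\dim Y},
\]
where $Y$ ranges over the balanced layers.
\end{theorem}

\begin{proof}
By Theorem~\ref{mainthm} and M\"obius inversion,
\[
b^q(t)=b^q(Y(t))=\sum_{Y\supseteq Y(t)}c^q(Y)=\sum_{Y\ni t}c^q(Y).
\]
Since $N$ is invertible in $K$, the space $H^q(U_N,K)$ is the direct sum of the
spaces $H^q(U,K_t)$ with $t^N=1$. It remains to count these characters on each
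layer $Y$. A torus over $K$ is a divisible group, so $Y$ contains such a
character if and only if $o(Y)$ divides~$N$. In that case it contains exactly
$N^{\dim Y}$ of them.
\end{proof}

\begin{example}
Let $\cA$ consist of $d\ge 2$ points in $\Pbb^1$. The only balanced sets are
$\emptyset$ and $\cA$, and the layers are $\Tbb$ and $\{1\}$. We have
$c^1(\Tbb)=d-2$ and $c^1(\{1\})=1$, so Theorem~\ref{period} gives
$\dim H^1(M_N,K)=(d-2)N^{d-1}+1$. This agrees with Schreier's formula for the
rank of a subgroup of finite index in a free group.
\qede
\end{example}

\subsection{}
Theorem~\ref{relthm} holds over any ring, and this gives access to integral
homology, including the primes that divide the degree of the cover.

\begin{theorem}\label{torsion}
There is a positive integer $e$ such that, for every finite quotient $G$ of $H_1$
and every $q$, the torsion subgroup of $H^q(U_G,\Zbb)$ is annihilated by
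$e\,|G|^{q+2}$.
\end{theorem}

The torsion subgroups of $H_q$ and $H^{q+1}$ are isomorphic, so this completes
the proof of Theorem~\ref{covintro}.

\begin{proof}
Let $R\subseteq\Cbb$ be the ring generated by all roots of unity, and let $R_0$ be
the subring generated by the $\delta$-th roots of unity. Then $R$ is flat over the
Dedekind domain~$R_0$. A complex character $t$ of finite order determines a local
system $R_t$ of free $R$-modules of rank~$1$.

For each $S\subseteq I$, fix $g$ and $f$ as in Lemma~\ref{choice} and a small
$\eps$, and write $U^S$ for the corresponding set $U_{<\eps}$. Both $U$ and $U^S$
are semialgebraic, so they have the homotopy types of finite complexes. If
$t_0^\delta=1$, it follows that $H^q(U,U^S;R_{t_0})$ is obtained by extension of
scalars from a finitely generated $R_0$-module. The latter is the sum of a
projective module and a finite one. There are finitely many $S$ and $t_0$, and
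finitely many nonzero groups, so a single positive integer $e$ annihilates the
torsion of all the groups $H^q(U,U^S;R_{t_0})$ with $t_0^\delta=1$.

Now let $N=|G|$, let $t$ be a complex character of $G$, and let $S=S(t)$. Then $t$
factors through $Q_{S^b}$. Choose a splitting of this group into its torsion
subgroup and a free group. Let $t_0$ agree with $t$ on the first summand and be
trivial on the second. Then $t_0^\delta=1$, and $t/t_0$ is a character of finite
order pulled back by $g$. By Theorem~\ref{relthm},
\[
H^q(U,U^S;R_t)\cong H^q(U,U^S;R_{t_0}),
\]
so the torsion of this group is annihilated by $e$.

For $i\in I_+$ we have $i\notin S$, so $t(\gamma_i)$ is an $N$-th root of unity
different from $1$. Thus $t(\gamma_i)-1$ divides $N$ in $R$. By
Lemma~\ref{small}(b), the outer terms of the exact sequence
\[
H^{q-1}(U^S,R_t)\to H^q(U,U^S;R_t)\to H^q(U,R_t)\to H^q(U^S,R_t)
\]
are annihilated by $N^{q+1}$. If $x\in H^q(U,R_t)$ is a torsion class, then
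$N^{q+1}x$ is the image of a relative class $y$. This class is torsion, because
its image is torsion and the first term of the sequence is a torsion group. Hence
$ey=0$, and therefore $eN^{q+1}x=0$.

Finally, $H^q(U_G,R)=H^q(U,R[G])$. Fourier inversion on $G$ gives equivariant maps
\[
R[G]\to\bigoplus_t R_t\to R[G],
\]
where $t$ ranges over the characters of $G$, whose composition is multiplication
by $N$. It follows that $eN^{q+2}$ annihilates the torsion of
$H^q(U_G,R)=H^q(U_G,\Zbb)\otimes R$. Since $R$ is faithfully flat over $\Zbb$, the
group $H^q(U_G,\Zbb)$ embeds in this one, and the statement follows.
\end{proof}

\begin{remark}
Assign relatively prime positive multiplicities $m_H$ to the hyperplanes of an
arrangement $\cA$. The Milnor fiber of the resulting polynomial is a cyclic cover
of $M$ of degree $N=\sum_H m_H$. Theorem~\ref{torsion} shows that a prime
occurring as the order of a torsion class in its homology divides either $N$ or
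an integer depending only on $\cA$, whatever the multiplicities.

Such a bound fails for finite complexes in general. The torsion in the first
homology of the $N$-fold cyclic cover of the figure-eight knot complement is
generated by two elements, and its order grows exponentially with $N$.
\qede
\end{remark}

\end{document}
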